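\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{properties}[theorem]{Properties}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sm}{\mathbf{Sm}/k}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\SHS}{\mathcal{SH}_{S^1}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The positive slices of a cohomology theory are motives}
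\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an infinite perfect field. We prove that every slice of positive weight of an $S^1$-spectrum over $k$, or of a simply connected motivic space, comes from a module over motivic cohomology. This answers a question of Marc Levine. The proof rests on a suspension theorem for $\Gm$ that holds with integer coefficients, in every characteristic and in every weight $q\geq 1$. As an application, we obtain Murthy's splitting conjecture in odd characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an infinite perfect field and let $\Sm$ be the category of smooth separated $k$-schemes of finite type. By a cohomology theory we mean a presheaf of spectra on $\Sm$ that is homotopy invariant and satisfies Nisnevich excision. These theories form the category $\SHS(k)$ of $S^1$-spectra. They are not required to have transfers or $\PP^1$-deloopings. Those with infinitely many such deloopings are the values of the right adjoint in the $\Gm$-stabilization adjunction
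\[ \sigma:\SHS(k)\rightleftarrows \SH(k):\omega .\]

Put $T=\A^1/\Gm$. An object of either category is \emph{$q$-effective} if it lies in the localizing subcategory generated by the objects $T^q\wedge U_+$ with $U\in\Sm$. Let $f_qE\to E$ be the universal map from a $q$-effective object, and let $s_qE=f_qE/f_{q+1}E$ be the $q$th \emph{slice}. This tower can be described by supports. Levine \cite{HCT} identified $f_qE(X)$ with the spectrum $E^{(q)}(X)$ of classes on $\Delta^\bullet\times X$ whose supports have codimension at least $q$ on every face. Ross \cite{Ross} showed that, for $X$ affine or projective, one may use instead the quasi-finite supports of Friedlander and Suslin \cite{FS}.

These models give a spectral sequence for every theory, and to use it one must know the layers. For algebraic $K$-theory the layers are motivic cohomology. For a theory of the form $\omega\mathcal E$ they come from modules over the motivic cohomology spectrum $H\Z$. In \cite{ST}, which also contains the conjecture studied by Ross, Levine asked what must be assumed of a general theory for its slices to be Eilenberg--Mac Lane spectra of motives. He showed that the zeroth slice need not be one, and that the higher slices admit filtrations whose graded pieces are. We show that in positive weight nothing need be assumed.

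The same holds unstably. Say that a pointed simply connected motivic space $\X$ has \emph{weight $\leq q$} if $\Omega_{\Gm}^{q+1}\X$ is contractible, and let $\X\to P_q\X$ be the universal map to a space of weight $\leq q$. The symbols $\Sigma^\infty$ and $\Omega^\infty$ always refer to $S^1$-stabilization.

\begin{theorem}[\ref{range}, \ref{motives}, \ref{unstable slices}]\label{intro slices}
Let $q\geq 1$.
\begin{enumerate}
\item For $q<r\leq 2q$, the functor $\omega$ is an equivalence from the $q$-effective $\PP^1$-spectra with $f_r=0$ to the $q$-effective $S^1$-spectra with $f_r=0$.
\item For every $E\in\SHS(k)$, the slice $s_qE$ is naturally $\omega$ of an $H\Z$-module. If $k$ has characteristic zero, or if the characteristic acts invertibly on $E$, then $s_qE$ is the Eilenberg--Mac Lane spectrum of $B_q(q)[2q]$ for a birational motive $B_q=B_q(E)$.
\item For every pointed simply connected motivic space $\X$, the fiber of $P_q\X\to P_{q-1}\X$ is the infinite loop space of an $H\Z$-module that is a $q$th slice.
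\end{enumerate}
\end{theorem}

We deduce this from a suspension theorem. A spectrum is \emph{$r$-connective} if its homotopy sheaves vanish in degrees below $r$. A pointed space is $q$-effective if its suspension spectrum is.

\begin{theorem}[\ref{stable suspension}, \ref{unstable suspension}]\label{intro suspension}
Let $q\geq 1$.
\begin{enumerate}
\item If $E\in\SHS(k)$ is $q$-effective, the cofiber of $E\to\omega\sigma E$ is $2q$-effective. If $E$ is also $r$-connective, this cofiber is $(r+q)$-connective.
\item If $\X$ is a $q$-effective and $(r-1)$-connected pointed motivic space with $r\geq 2$, the fiber of $\X\to\Omega^\infty_{\PP^1}\Sigma^\infty_{\PP^1}\X$ is $2q$-effective and $(r+\min(r,q)-2)$-connected.
\end{enumerate}
\end{theorem}

\begin{corollary}[\ref{conservative}, \ref{murthy}]\label{intro cor}\leavevmode
\begin{enumerate}
\item The functor $\sigma$ is conservative on $1$-effective bounded below spectra.
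\item Suppose $k$ is algebraically closed of characteristic $\neq 2$. A vector bundle of rank $d\geq1$ on a smooth affine $k$-variety of dimension $d+1$ has a trivial summand of rank one if and only if its Chern class $c_d$ vanishes.
\end{enumerate}
\end{corollary}

The closest earlier result is the $\PP^1$-Freudenthal theorem of Asok, Bachmann and Hopkins \cite{ABH}. In the language of weak cellular classes, they obtain the estimates of Theorem \ref{intro suspension}(2) for $q\geq2$, in characteristic zero or after inverting the characteristic. Under those hypotheses Theorem \ref{intro slices} could be extracted from their work. They deduce Corollary \ref{intro cor}(2), which is Murthy's conjecture, in characteristic zero, and they expect the case $q=1$ of their theorem to follow from unpublished results of Morel. To our knowledge, the integral statements in positive characteristic and a proof in weight one are new here. Conservativity was studied by Bachmann and Yakerson \cite{BY}, and proved by Bachmann \cite{Bac} under a stronger effectivity hypothesis.

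The proof in \cite{ABH} goes through symmetric powers, the norm residue theorem and the real \'etale topology. We use none of these, nor the recent results of Bachmann and Hopkins \cite{BH} on Eilenberg--Mac Lane spaces at the characteristic. Our argument is a study of supports. By a theorem of Garkusha and Panin \cite{GP}, a stable map from $U$ to $T^q$ is described by a subscheme of $\A^n_U$, finite over $U$ and cut out by $q+n$ equations. For general equations such a support meets a fiber in codimension $q$, and meets it twice in codimension $2q$. The supports that meet each fiber at most once can be moved to supports with linear equations, and these form a Thom space that agrees with $T^q$ in the required range.

This imitates the general position proof of the classical Freudenthal theorem. The idea of reading effectivity from the geometry of a model for an infinite loop space is due to Voevodsky \cite{Voe}, and was applied to framed Hilbert schemes by Bachmann and Elmanto \cite{BE}. Our way of changing the equations of a support is adapted from \cite[\S2.2]{EHKSY}.

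\section{Effectivity and framed supports}

\subsection{Effectivity and connectivity}

We work in $\infty$-categories, so quotients are homotopy cofibers. Motivic spaces and $S^1$-spectra are regarded as $\A^1$-invariant Nisnevich sheaves, and $\pi_i$ denotes a homotopy sheaf. We use the following results of Morel \cite{MorelConn}, \cite[Ch.~6]{Morel}.

\begin{properties}\label{morel}\leavevmode
\begin{enumerate}
\item Motivic localization preserves the connectivity of spaces and of spectra. A spectrum whose homotopy sheaves vanish is zero.
\item The homotopy sheaves of an $S^1$-spectrum, and the sheaves $\pi_i$ ($i\geq2$) of a motivic space, are strictly $\A^1$-invariant. Such sheaves $M$ form an abelian category, and each has an Eilenberg--Mac Lane spectrum $HM\in\SHS(k)$.
\item The contraction $M\mapsto M_{-1}$ is exact, and $\pi_i\Omega_{\Gm}E=(\pi_iE)_{-1}$ for spectra and for connected spaces $E$.
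\item If $\X$ is $(r-1)$-connected with $r\geq2$, then $\pi_i\X\to\pi_i\Sigma^\infty\X$ is an isomorphism for $i\leq 2r-2$ and an epimorphism for $i=2r-1$.
\end{enumerate}
\end{properties}

For $c\geq0$, let $\V(c)\subset\SHS(k)$ be the smallest class that contains the spectra $T^c\wedge U_+$ and is closed under colimits and extensions. It is closed under retracts and under smash product with any $U_+$, and it contains $\V(c+1)$. We say that a pointed presheaf lies in $\V(c)$ if its suspension spectrum does.

\begin{lemma}\label{effective}\leavevmode
\begin{enumerate}
\item If $U\in\Sm$ and $Z\subset U$ is closed of codimension $\geq c$, then $U/(U\setminus Z)\in\V(c)$.
\item Objects of $\Sigma^{r-c}\V(c)$ are $c$-effective and $r$-connective. If $E$ is $r$-connective, then $f_cE\in\Sigma^{r-c}\V(c)$.
\item A bounded below spectrum $E$ is $c$-effective if and only if $[E,\Sigma^iHM]=0$ for all $i$ and all strictly $\A^1$-invariant $M$ with $M_{-c}=0$.
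\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $k$ is perfect, $Z$ has a stratification by smooth subschemes with trivial normal bundles. Apply homotopy purity \cite{MV} to each stratum.

(2) The first assertion follows from \ref{morel}(1). For the second we may suppose $r=c$. The class $\V(c)$ is the nonnegative part of a $t$-structure \cite[1.4.4.11]{HA}. Hence there is a cofiber sequence $E'\to E\to E''$ with $E'\in\V(c)$ and $\pi_i\Omega^c_TE''=0$ for $i\geq0$. Since $E''$ is $c$-connective, \ref{morel}(3) gives the same vanishing for $i<0$. Thus $\Omega_T^cE''=0$ and $E'=f_cE$.

(3) If $M_{-c}=0$ then $\Omega^c_THM=0$, which gives one direction. For the other, put $A=E/f_cE$. It is bounded below by (2), and $\Omega^c_TA=0$. If $A\neq0$, its lowest nonzero homotopy sheaf $M=\pi_jA$ satisfies $M_{-c}=0$, and $[E,\Sigma^jHM]=[A,\Sigma^jHM]=\Hom(M,M)\neq0$.
\end{proof}

\subsection{Framed supports}\label{framed}

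From here until Section \ref{stabilization}, we fix $q\geq1$ and an affine $Y\in\Sm$ with an \'etale morphism $\epsilon:Y\to\A^m$. The coordinates on $\A^n$ are $a_1,\dots,a_n$.

For $U\in\Sm$, let $\Fr_n(U)$ be Voevodsky's set of triples $(Z,\phi,g)$ of the following kind. The \emph{support} $Z\subset\A^n_U$ is a closed subscheme finite over $U$. The pair $(\phi,g)$ is the germ of a morphism from an \'etale neighborhood of $Z$ to $\A^{q+n}\times Y$. The zero scheme $V(\phi)$ is $Z$. The empty support is the base point. One has $\Fr_0=T^q\wedge Y_+$, and there are maps $\Fr_n\to\Fr_{n+1}$ sending $(Z,\phi,g)$ to $(Z\times0,(\phi,a_{n+1}),g)$.

\begin{theorem}[Garkusha--Panin {\cite[Thm.~4.1]{GP}}]\label{GP}
After motivic localization, the map $\Fr_0\to\colim_n\Fr_n$ is the unit
\[T^q\wedge Y_+\longrightarrow\Omega^\infty_{\PP^1}\Sigma^\infty_{\PP^1}(T^q\wedge Y_+).\]
\end{theorem}

See also \cite{EHKSY,BENotes} for the underlying results over an arbitrary infinite perfect field.

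It is convenient to remember the equations only to first order. Let $N_n(U)$ be the set of triples $(Z,\bar\phi,g)$, where $Z\subset\A^n_U$ is a closed subscheme finite over $U$ with ideal $I$, where $\bar\phi$ is a list of $q+n$ sections generating $I/I^2$, and where $g:Z\to Y$ is a morphism. This is a presheaf under base change, and there is a restriction map $\Fr_n\to N_n$.

The support condition we need is
\[N_n^1(U)=\{(Z,\bar\phi,g)\in N_n(U): Z\to U\text{ is a closed immersion}\}.\]
A finite morphism is a closed immersion exactly when its geometric fibers have length at most one. So this condition is open on $U$ and is compatible with base change.

\section{Moving framed supports}

\subsection{Changing the equations}

\begin{lemma}\label{convex}
Let $F\to G$ be a map of presheaves of sets on $\Sm$. Suppose that
\begin{enumerate}
\item $F(U)\to G(U)$ is surjective for affine $U$, and
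\item there is a map $h:(F\times_GF)\times\A^1\to F$ over $G$ with $h(x,y,0)=x$ and $h(x,y,1)=y$.
\end{enumerate}
Then $F\to G$ is a motivic equivalence, and so is every base change of it.
\end{lemma}

\begin{proof}
The hypotheses are stable under base change. Up to Zariski local equivalence, $G$ is the colimit of the affine schemes $U$ mapping to it, and $F$ is the colimit of the presheaves $F\times_GU$. By (1) the map $F\times_GU\to U$ has a section. By (2) this section is an $\A^1$-homotopy inverse.
\end{proof}

We will verify the hypotheses by means of two elementary facts. Let $Z$ be a closed subscheme of a scheme $W$, with ideal $I$.
\begin{itemize}
\item[(N)] If $\phi$ is a list of sections of $I$ that generates $I/I^2$, then $Z$ is open and closed in $V(\phi)$. This is Nakayama's lemma.
\item[(E)] Given $g:Z\to Y$ and an extension $\gamma:W\to\A^m$ of $\epsilon g$, there is a unique germ of a lift of $\gamma$ to $Y$, on an \'etale neighborhood of $Z$, that extends $g$. This holds because $\epsilon$ is \'etale.
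\end{itemize}

We also need a version of $\Fr_n$ with polynomial equations. Let $H_n(U)$ be the set of quadruples $(\phi,\gamma,Z,g)$ where
\[\phi:\A^n_U\to\A^{q+n},\qquad \gamma:\A^n_U\to\A^m\]
are morphisms, $Z$ is an open and closed subscheme of $V(\phi)$ that is finite over $U$, and $g:Z\to Y$ satisfies $\epsilon g=\gamma|_Z$. Restriction gives a map $H_n\to N_n$. Let $H^1_n$ be the preimage of $N_n^1$.

\begin{proposition}\label{equations}
The maps $\Fr_n\to N_n$, $H_n\to N_n$ and $H_n^1\to N_n^1$ are motivic equivalences.
\end{proposition}

\begin{proof}
We apply Lemma \ref{convex}. By (N), a lift of $(Z,\bar\phi,g)\in N_n(U)$ to $H_n(U)$ is the same as a lift $\phi$ of $\bar\phi$ to $I$ together with an extension $\gamma$ of $\epsilon g$ to $\A^n_U$. These exist when $U$ is affine. Given two lifts and $s\in\OO(U)$, the pair
\begin{equation}\label{interpolate}
\big((1-s)\phi+s\phi',\ (1-s)\gamma+s\gamma'\big)
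\end{equation}
is a third, and this defines $h$. By (N) and (E), a lift to $\Fr_n(U)$ is the germ along $Z$ of such a pair $(\phi,\gamma)$, so the same argument applies. The third map is a base change of the second.
\end{proof}

\subsection{Supports meeting a fiber twice}

\begin{proposition}\label{twice}
The quotient $N_n/N_n^1$ lies in $\V(2q)$.
\end{proposition}

\begin{proof}
By Proposition \ref{equations} we may consider $H_n/H_n^1$ instead. For $d\geq1$ let $P$ be the affine space of pairs $(\phi,\gamma)$ of polynomial maps of degree $\leq d$. Let $H\subset H_n$ and $H^1\subset H^1_n$ be the subpresheaves lying over $P$. Since $H_n/H^1_n$ is the colimit over $d$ of the quotients $H/H^1$, it suffices to treat these.

\emph{Step 1. $H$ is an algebraic space \'etale over $P$.} Consider the affine $P$-scheme
\[R=\{(\phi,\gamma,a,y)\in P\times\A^n\times Y:\ \phi(a)=0,\ \gamma(a)=\epsilon(y)\}.\]
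The functor that sends a $P$-scheme $U$ to the set of open subschemes of $R_U$ finite over $U$ is an algebraic space \'etale over $P$. This is true for any separated morphism of finite type \cite[More on Groupoids in Spaces, ``The finite part of a morphism'']{Stacks}. Now $R_U$ is \'etale over $V(\phi)$. So a pair $(Z,g)$ is the same as an open subscheme of $R_U$, finite over $U$, that maps by a closed immersion to $\A^n_U$. The last condition is open on $U$. Hence $H$ is an open subspace of this algebraic space, and $H^1$ is open in $H$.

\emph{Step 2. The complement of $H^1$ has codimension $\geq 2q$.} Its image in $P$ is contained in the set of $(\phi,\gamma)$ for which $V(\phi)$ contains, geometrically, a subscheme $\zeta$ of length two. The Hilbert scheme of such $\zeta\subset\A^n$ has dimension at most $2n$. For fixed $\zeta$, polynomials of degree $\leq1$ surject onto $\OO_\zeta$, so the condition $\phi|_\zeta=0$ has codimension $2(q+n)$. The set in question therefore has codimension at least $2(q+n)-2n=2q$ in $P$.

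\emph{Step 3. Descent.} The algebraic space $H$ is quasi-separated, so each of its points has an affine \'etale neighborhood with trivial residue field extension. The disjoint union of these neighborhoods is a Nisnevich cover of $H$. Each term of its \v Cech nerve is a disjoint union of schemes $W\in\Sm$ that are \'etale over $P$. Hence $H/H^1$ is, up to Nisnevich local equivalence, a colimit of quotients $W/(W\times_HH^1)$. These lie in $\V(2q)$ by Step 2 and Lemma \ref{effective}(1).
\end{proof}

\subsection{Supports meeting each fiber at most once}

Let $L_n$ be the smooth scheme of affine linear maps $\phi:\A^n\to\A^{q+n}$ with injective linear part. The scheme $D_n=\{(\phi,a):\phi(a)=0\}$ embeds in $L_n$ as a smooth closed subscheme of codimension $q$. Define the Nisnevich sheaf
\[\Lambda_n=L_n/(L_n\setminus D_n).\]
Then $\Lambda_0=T^q$, and $\phi\mapsto(\phi,a_{n+1})$ defines a map $\Lambda_n\to\Lambda_{n+1}$.

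By Voevodsky's lemma \cite[\S3]{GP}, a section of $\Lambda_n\wedge Y_+$ over $U$ consists of a closed subset $C\subset U$ and the germ of a morphism $(\phi,g):W\to L_n\times Y$ on an \'etale neighborhood $W$ of $C$, such that $\phi^{-1}(D_n)$ has underlying set $C$. Regarding $\phi$ and $g$ as morphisms on $\A^n_W$ gives a map
\[\lambda_n:\Lambda_n\wedge Y_+\to\Fr_n .\]
These maps are compatible as $n$ varies, and $\lambda_0$ is the identity. The support of $\lambda_n(\phi,g)$ is isomorphic to the closed subscheme $\phi^{-1}(D_n)$ of $U$. So the composite of $\lambda_n$ with $\Fr_n\to N_n$ lands in $N_n^1$.

\begin{proposition}\label{once}
The map $\Lambda_n\wedge Y_+\to N_n^1$ is a motivic equivalence.
\end{proposition}

\begin{proof}
Let $(Z,\bar\phi,g)\in N^1_n(U)$. Let $I$ be the ideal of $Z$, and identify $Z$ with a closed subscheme $C\subset U$ with ideal $J$.

Suppose that, on an \'etale neighborhood $W$ of $C$, we are given a lift $\phi$ of $\bar\phi$ to $I$ that is affine linear in $a$. By (N), $Z$ is open and closed in $V(\phi)$. Over a point of $C$, the fiber of $V(\phi)$ is an affine linear subspace with an isolated point, so the linear part of $\phi$ is injective there. After shrinking $W$ we may suppose it is injective everywhere. Then $V(\phi)\to W$ is a closed immersion, and after shrinking again we have $V(\phi)=Z$.

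Together with (E), this shows that a lift of $(Z,\bar\phi,g)$ to $\Lambda_n\wedge Y_+$ is the same as the germ along $C$ of a pair $(\phi,\gamma)$, where $\phi$ is an affine linear lift of $\bar\phi$ and $\gamma:W\to\A^m$ extends $\epsilon g$. Formula \eqref{interpolate} preserves such pairs, which gives hypothesis (2) of Lemma \ref{convex}.

If $U$ is affine, lift the restriction of $a_i$ to $Z\cong C$ to a function $z_i\in\OO(U)$. Then $I$ is generated by $J$ and the $a_i-z_i$. These affine linear polynomials generate $I/I^2$ as an $\OO(U)$-module, so $\bar\phi$ has an affine linear lift. The map $\epsilon g$ extends to $U$. This gives hypothesis (1).
\end{proof}

\begin{proposition}\label{stiefel}
The cofiber of $\Lambda_n\to\Lambda_{n+1}$ lies in $\V(2q+n)$.
\end{proposition}

\begin{proof}
Put $l=q+n+1$ and $B=\A^l\setminus0$, and define $v:L_{n+1}\to B$ by $v(\phi)=\partial\phi/\partial a_{n+1}$. The group $GL_l$ acts on $L_{n+1}$ by composition. It preserves $D_{n+1}$, and $v$ is equivariant. Hence the pair $(L_{n+1},D_{n+1})$ is Zariski locally trivial over $B$. For a smooth subscheme $B'\subset B$ put
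\[\Lambda(B')=v^{-1}(B')/(v^{-1}(B')\setminus D_{n+1}),\]
so that $\Lambda(B)=\Lambda_{n+1}$. Consider the subschemes
\[B_0=\{v_l=1\},\qquad B_1=\{(v_1,\dots,v_{l-1})\neq0\}\]
and the last basis vector $e_l\in B_0$. We make three observations.

First, a point of $v^{-1}(e_l)$ has the form $(\phi',a_{n+1}+\ell)$, with $\phi'\in L_n$ and $\ell$ an arbitrary affine linear function of $a_1,\dots,a_n$. It has a zero exactly when $\phi'$ does. Thus $\Lambda_n\simeq\Lambda(e_l)$. Unipotent matrices trivialize the pair over $B_0\cong\A^{l-1}$, so also $\Lambda(e_l)\simeq\Lambda(B_0)$.

Second, $\Lambda(B_0\cap B_1)\to\Lambda(B_1)$ is a motivic equivalence. Indeed $B_1=(\A^{l-1}\setminus0)\times\A^1$. Let $O$ be an open subset of $\A^{l-1}\setminus0$ on which some $v_i$ is invertible. The shears $v_l\mapsto v_l+tv_i$ identify the pair over $O\times\A^1$ with the product of $\A^1$ and the pair over $O\times\{1\}$. The claim follows by Zariski descent.

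Third, the complement of $B_1$ has codimension $l-1$ in both $B$ and $B_0$. Its preimage in $D_{n+1}$ therefore has codimension $q+l-1=2q+n$ in $L_{n+1}$, and likewise in $v^{-1}(B_0)$. By Lemma \ref{effective}(1), both terms of
\[\Lambda(B_0)/\Lambda(B_0\cap B_1)\longrightarrow\Lambda(B)/\Lambda(B_1)\]
lie in $\V(2q+n)$. By the first two observations, the cofiber of this map is the cofiber of $\Lambda_n\to\Lambda_{n+1}$.
\end{proof}

\begin{corollary}\label{generators}
The cofiber of $T^q\wedge Y_+\to\Omega^\infty_{\PP^1}\Sigma^\infty_{\PP^1}(T^q\wedge Y_+)$ lies in $\V(2q)$.
\end{corollary}

\begin{proof}
By Theorem \ref{GP} it suffices to treat $\Fr_0\to\Fr_n$ for each $n$. By Proposition \ref{equations} this map is equivalent to the composite
\[\Lambda_0\wedge Y_+\to\Lambda_n\wedge Y_+\to N_n^1\to N_n.\]
The three cofibers lie in $\V(2q)$ by Propositions \ref{stiefel}, \ref{once} and \ref{twice}.
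\end{proof}

\subsection{Extension to all effective spectra}\label{stabilization}

\begin{theorem}\label{stable suspension}
Let $q\geq1$ and let $E\in\SHS(k)$ be $q$-effective. Then the cofiber $C(E)$ of $E\to\omega\sigma E$ is $2q$-effective. If $E$ is $r$-connective, then $C(E)$ is $(r+q)$-connective.
\end{theorem}

\begin{proof}
Since $\sigma$ preserves compact generators, $\omega$ preserves colimits, and hence so does $C$. By Zariski descent, the spaces $\X=T^q\wedge Y_+$ with $Y$ as in Section \ref{framed} generate $\V(q)$ under colimits and extensions. We will show that $C(\Sigma^\infty\X)\in\V(2q)$. It then follows that $C$ takes $\V(q)$ into $\V(2q)$, and $q$-effective spectra to $2q$-effective ones. By Lemma \ref{effective}(2), a $q$-effective $r$-connective spectrum lies in $\Sigma^{r-q}\V(q)$, and objects of $\Sigma^{r-q}\V(2q)$ are $(r+q)$-connective.

Put $N=\omega\sigma\Sigma^\infty\X$. It is connective by \ref{morel}(1) and (3). For a pointed simplicial set $K$, let $A(K)$ be the suspension spectrum of the cofiber of
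\[K\wedge\X\longrightarrow\Omega^\infty(K\wedge N).\]
Because $N=\colim_l\Sigma^{-l}\Sigma^\infty\Omega^\infty(S^l\wedge N)$, we have
\[C(\Sigma^\infty\X)=\colim_l\Sigma^{-l}A(S^l).\]
The functor $\Omega^\infty$ commutes with geometric realizations of connective spectra. So $A(S^l)$ is the realization of $j\mapsto A(S^l_j)$, where $S^l_j$ is the finite pointed set of $j$-simplices of $\Delta^l/\partial\Delta^l$.

Corollary \ref{generators}, applied to a disjoint union of copies of $Y$, shows that $A(S^l_j)\in\V(2q)$. Moreover $A(S^l_j)=0$ for $j<l$. The $j$th layer in the skeletal filtration of $A(S^l)$ is the $j$-fold suspension of a retract of $A(S^l_j)$. Hence $\Sigma^{-l}A(S^l)\in\V(2q)$ for every $l$.
\end{proof}

\begin{corollary}\label{conservative}
If $E\in\SHS(k)$ is $1$-effective and bounded below, and $\sigma E=0$, then $E=0$.
\end{corollary}

\begin{proof}
We have $C(E)=\Sigma E$. So if $E$ is $q$-effective and $r$-connective, it is also $2q$-effective and $(r+q-1)$-connective. Taking $q=1,2,4,\dots$ in turn, we find that all homotopy sheaves of $E$ vanish.
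\end{proof}

\section{Slices}

\subsection{Slices of cohomology theories}

\begin{theorem}\label{range}
Let $1\leq q<r\leq2q$. Then $\omega$ restricts to an equivalence from the $q$-effective objects of $\SH(k)$ with $f_r=0$ to the $q$-effective objects of $\SHS(k)$ with $f_r=0$. Its inverse is $E\mapsto\sigma E/f_r\sigma E$.
\end{theorem}

\begin{proof}
Let $c\geq1$. The functor $\omega$ preserves colimits, and by Theorem \ref{stable suspension} it takes the generators $\sigma(T^c\wedge U_+)$ to $c$-effective spectra. So it preserves $c$-effective objects. By adjunction it also preserves the objects with $f_c=0$. Hence $\omega f_c\simeq f_c\omega$, as was first proved in \cite{HCT}.

It follows that $\omega$ restricts to a functor between the two subcategories, with the stated left adjoint. The unit at $E$ is obtained from $E\to\omega\sigma E$ by passing to the quotient by $f_r$. It is an equivalence because $C(E)$ is $2q$-effective, hence $r$-effective. Finally, $\omega$ is conservative on effective $\PP^1$-spectra, so the adjunction is an equivalence.
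\end{proof}

Recall that a motive $B\in DM^{\mathrm{eff}}(k)$ is \emph{birational} if $\underline{\Hom}(\Z(1),B)=0$.

\begin{corollary}\label{motives}
Let $E\in\SHS(k)$ and $q\geq1$. Then $s_qE\simeq\omega(s_q\sigma f_qE)$, and $s_q\sigma f_qE$ is naturally an $H\Z$-module. Suppose that $k$ has characteristic zero, or that its characteristic acts invertibly on $E$. Then there is a birational motive $B_q$, natural in $E$, such that $s_qE$ is the Eilenberg--Mac Lane spectrum of $B_q(q)[2q]$.
\end{corollary}

\begin{proof}
The equivalence follows from Theorem \ref{range} with $r=q+1$. The zeroth slice of the sphere spectrum is $H\Z$ \cite[Thm.~10.5.1]{HCT}, and every slice in $\SH(k)$ is naturally a module over it \cite{Pelaez,GRSO}. Under the additional hypothesis, the modules in question are the objects of $DM(k)$, with the characteristic exponent inverted \cite{RO,HKO}. Let $B_q$ be the motive corresponding to $\Sigma_T^{-q}s_q\sigma f_qE$. Its underlying spectrum is effective, so its bar resolution by free $H\Z$-modules shows that $B_q$ is an effective motive. It is birational because its underlying spectrum has $f_1=0$.
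\end{proof}

\begin{remark}
Under the additional hypothesis of Corollary \ref{motives}, Levine's description of $f_q$ gives
\[\pi_i\big(E^{(q)}(X)/E^{(q+1)}(X)\big)\cong \mathbb H^{2q-i}\big(X,B_q(q)\big)\qquad(q\geq1)\]
for every $X\in\Sm$. By \cite{Ross}, these are also the layers of the tower with quasi-finite supports when $X$ is affine or projective. Thus every theory has a spectral sequence of Friedlander--Suslin type whose terms in positive weight are motivic cohomology groups with coefficients.
\end{remark}

\subsection{Slices of spaces}

Two lemmas carry effectivity from spectra to spaces. Results of this kind are developed in \cite[\S3]{ABH}; we give direct proofs of what we need.

\begin{lemma}\label{loops}
Let $\X$ be a pointed motivic space and let $N$ be a $1$-connective $q$-effective spectrum. Suppose that a map $\Sigma^\infty\X\to N$ has $c$-effective cofiber, where $c\leq 2q$. Then the adjoint map $\X\to\Omega^\infty N$ has $c$-effective cofiber.
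\end{lemma}

\begin{proof}
Apply the Goodwillie tower of $\Sigma^\infty\Omega^\infty$ \cite{AK} to the sections of $N$ and sheafify. Its first stage is $N$ and its $l$th layer is $(N^{\wedge l})_{h\Sigma_l}$. Since $N$ is $1$-connective, the connectivity of the map from $\Sigma^\infty\Omega^\infty N$ to the $l$th stage tends to infinity. The motivic localization of the $l$th layer is $lq$-effective.

Let $M$ be strictly $\A^1$-invariant with $M_{-c}=0$. The layers with $l\geq2$ have no nonzero maps to any $\Sigma^iHM$. So in
\[\Sigma^\infty\X\to\Sigma^\infty\Omega^\infty N\to N,\]
the second map and the composite both induce bijections on $[-,\Sigma^iHM]$ for all $i$. Hence so does the first map, and Lemma \ref{effective}(3) applies.
\end{proof}

\begin{lemma}\label{fiber}
Let $\F\to\X\to\B$ be a fiber sequence of pointed motivic spaces with $\B$ simply connected. If $\B/\X$ is $c$-effective, then so is $\F$.
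\end{lemma}

\begin{proof}
Suppose that $A=\Sigma^\infty\F/f_c\Sigma^\infty\F$ is nonzero. As in Lemma \ref{effective}(3), it has a lowest nonzero homotopy sheaf $M=\pi_jA$, and $M_{-c}=0$.

Let $G=\Omega\B$, a connected sheaf of groups. In Nisnevich sheaves we have $\X=\F_{hG}$ and $\B=*_{hG}$. The bar construction gives a filtration of $\Sigma^\infty(\B/\X)$ with layers
\[\Sigma^{l+1}\Sigma^\infty\F\wedge G^{\wedge l},\qquad l\geq0.\]
The smash product of a $c$-effective spectrum with any space is $c$-effective. So in computing maps from these layers to shifts of $HM$, we may replace $\Sigma^\infty\F$ by $A$. After this replacement the $l$th layer is $(j+1+2l)$-connective. The layers with $l\geq1$ therefore have no nonzero maps to $\Sigma^iHM$ for $i\leq j+2$, and
\[[\Sigma^\infty(\B/\X),\Sigma^{j+1}HM]=[A,\Sigma^jHM]=\Hom(M,M)\neq0.\]
This contradicts the $c$-effectivity of $\B/\X$.
\end{proof}

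\begin{theorem}\label{unstable suspension}
Let $q\geq1$ and $r\geq2$, and let $\X$ be a $q$-effective, $(r-1)$-connected pointed motivic space. Then the fiber of $\X\to\Omega^\infty_{\PP^1}\Sigma^\infty_{\PP^1}\X$ is $2q$-effective and $(r+\min(r,q)-2)$-connected.
\end{theorem}

\begin{proof}
The target is $\Omega^\infty N$ with $N=\omega\sigma\Sigma^\infty\X$. By Theorem \ref{stable suspension}, the cofiber of $\Sigma^\infty\X\to N$ is $2q$-effective and $(r+q)$-connective. In particular $N$ is $q$-effective and $r$-connective. The effectivity of the fiber now follows from Lemmas \ref{loops} and \ref{fiber}.

The map $\pi_i\Sigma^\infty\X\to\pi_iN$ is an isomorphism for $i\leq r+q-2$ and an epimorphism for $i=r+q-1$. Together with \ref{morel}(4), this gives the connectivity.
\end{proof}

Now let $\X$ be any pointed simply connected motivic space. By \ref{morel}(3), it has weight $\leq q$ exactly when $(\pi_i\X)_{-q-1}=0$ for all $i$. Equivalently, every map to $\X$ from a space $S^i\wedge\Gm^{\wedge(q+1)}\wedge U_+$ with $i\geq2$ is null. So $P_q\X$ is constructed by repeatedly attaching cones along such maps. It is simply connected by \ref{morel}(1), and $\Sigma^\infty(P_q\X/\X)$ is $(q+1)$-effective and $3$-connective. We have $P_{q-1}P_q\X=P_{q-1}\X$.

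\begin{theorem}\label{unstable slices}
Let $q\geq1$, and let $\F$ be the fiber of $P_q\X\to P_{q-1}\X$. Then $\F$ is $q$-effective, and the natural map $\F\to\Omega^\infty s_q\Sigma^\infty\F$ is an equivalence. In particular, $\F$ is the infinite loop space of the $H\Z$-module $s_q\sigma\Sigma^\infty\F$.
\end{theorem}

\begin{proof}
The spectrum $\Sigma^\infty(P_{q-1}\X/P_q\X)$ is $q$-effective and $3$-connective. Hence $\F$ is $q$-effective by Lemma \ref{fiber}. By \ref{morel}(4) the map $P_q\X\to P_{q-1}\X$ is an epimorphism on $\pi_2$, so $\F$ is simply connected. It has weight $\leq q$, being the fiber of a map between spaces of weight $\leq q$.

The spectrum $N=s_q\Sigma^\infty\F=\Sigma^\infty\F/f_{q+1}\Sigma^\infty\F$ is $2$-connective by Lemma \ref{effective}(2). So $\mathcal K=\Omega^\infty N$ is also simply connected of weight $\leq q$. Since $q+1\leq2q$, Lemma \ref{loops} shows that $\mathcal K/\F$ is $(q+1)$-effective.

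Suppose that $\F\to\mathcal K$ is not an equivalence, and let $M=\pi_j(\mathcal K,\F)$ be the first nonzero relative homotopy sheaf. It is strictly $\A^1$-invariant, and $M_{-q-1}=0$ by exactness of contraction. The relative Hurewicz theorem, applied on stalks, gives
\[[\Sigma^\infty(\mathcal K/\F),\Sigma^jHM]=\Hom(M,M)\neq0.\]
This contradicts Lemma \ref{effective}(3). The last assertion follows from Corollary \ref{motives}.
\end{proof}

\subsection{Splitting vector bundles}

We follow the strategy of Asok and Fasel \cite{AF4}, as does \cite{ABH}. We will not need to compute the relevant homotopy sheaf; it is enough that one of its contractions is torsion.

\begin{theorem}\label{murthy}
Let $k$ be algebraically closed of characteristic $\neq2$. Let $X$ be a smooth affine $k$-variety of dimension $d+1$, and let $V$ be a vector bundle of rank $d\geq1$ on $X$. Then $V$ has a trivial summand of rank one if and only if $c_d(V)=0$ in $CH^d(X)$.
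\end{theorem}

\begin{proof}
The condition is clearly necessary, and it is sufficient for $d=1$. The cases $d=2,3$ are proved in \cite{AF3,AF4}. Suppose $d\geq4$ and $c_d(V)=0$. Put $M=\pi_d(\A^d\setminus0)$. By the obstruction theory of \cite{AF4}, $V$ has a trivial summand of rank one provided two classes vanish. They lie in
\[H^d(X,\mathbf K^{MW}_d(\det V))\quad\text{and}\quad H^{d+1}(X,M(\det V)),\]
where the twists come from the action of $\Gm\subset GL_d$ on $\A^d\setminus0$. The first class maps to $c_d(V)$, up to sign.

On $X$ the sheaf $\mathbf I^{d+2}$ is zero, and $\mathbf I^{d+1}$ is the unramified cohomology sheaf $\mathcal H^{d+1}(\Z/2)$. So the kernel of the map from the first group to $CH^d(X)$ is a quotient of $H^d(X,\mathcal H^{d+1}(\Z/2))$. By the Bloch--Ogus spectral sequence, this is a subquotient of $H^{2d+1}_{\text{\'et}}(X,\Z/2)$, which vanishes as $X$ is affine. Thus the first class is zero. We show that the second group is zero.

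The space $\A^d\setminus0\simeq S^{d-1}\wedge\Gm^{\wedge d}$ is $d$-effective and $(d-2)$-connected. Since $d\leq2d-4$, Theorem \ref{unstable suspension} identifies $M$ with the corresponding $\PP^1$-stable homotopy sheaf. Consequently a unit $u$ acts on $M$ as multiplication by the form $\langle u\rangle$, and $M_{-d-1}(k)$ is the stable homotopy group $\pi_{2,1}$ of the sphere spectrum over $k$. As $-1$ is a square in $k$, the rational sphere spectrum represents rational motivic cohomology \cite[\S16.2]{CD}. This vanishes in negative weight, so $M_{-d-1}(k)$ is a torsion group.

Multiplication by $\alpha\in M_{-d-1}(k)$ is a $\Gm$-equivariant map $\mathbf K^{MW}_{d+1}\to M$. It induces
\[\alpha_*:H^{d+1}(X,\mathbf K^{MW}_{d+1}(\det V))\longrightarrow H^{d+1}(X,M(\det V)).\]
By the Rost--Schmid resolution \cite[Ch.~5]{Morel}, the target is generated by classes supported at closed points. All closed points are $k$-rational, so each such class lies in the image of some $\alpha_*$. The source is $CH^{d+1}(X)$, because $\mathbf I^{d+2}=0$ on $X$. This group is divisible, since the Picard group of a smooth affine curve over $k$ is divisible. As $\alpha$ has finite order, $\alpha_*=0$. Hence the target vanishes.
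\end{proof}

\begin{remark}
Weight zero cannot be included in Theorem \ref{intro slices}, by Levine's example \cite{ST}. In characteristic $p$ we obtain $H\Z$-modules integrally, but we identify them with complexes of presheaves with transfers only after inverting $p$, where the comparison of \cite{HKO} applies. We make no claim about the convergence of the slice tower of a spectrum or a space.
\end{remark}

\end{document}
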